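\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{hethm}{Theorem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cN}{{\mathcal N}}

\title[Stable decay beyond the $L^2$ rate]{Stable decay of multilinear oscillatory integrals beyond the $L^2$ rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much of the decay of an oscillatory integral acting on $2d$ bounded functions of one variable can survive perturbation of the phase. The $L^2$ theory gives the stable exponent $d/2$, while special phases reach $d-1/2$. We prove a stable estimate with exponent strictly greater than $d/2$ under a third-order condition, which can be met for every $d \geq 3$ and is generic for $d \geq 4$. No second-order condition can do this: the optimal exponent of almost every quadratic phase is exactly $d/2$. We also show that no stable exponent exceeds $3d/4$. The estimate is deduced from a discretized sum-product theorem by means of wave packets and ambiguity functions, and the obstructions are built from sheared arithmetic sets.
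\end{abstract}
\maketitle

\section{Formulation and Introduction}

Let $n = 2d$ be an even integer, $d \geq 2$, and let $\Phi$ be a smooth real function defined near the origin of $\R^n$. This paper concerns the form
\begin{equation} I_\lambda(f_1,\ldots,f_n) := \int_{\R^n} e^{i \lambda \Phi(x)} \prod_{j=1}^{n} f_j(x_j) \, dx, \qquad \lambda \geq 1. \label{form} \end{equation}
Write $\|I_\lambda\|_b$ for the supremum of its modulus over all measurable $f_j$ which are supported in $[-b,b]$ and bounded by $1$. Let $\gamma(\Phi)$ be the supremum of those $\gamma$ such that $\|I_\lambda\|_b = O(\lambda^{-\gamma})$ for some $b > 0$. We ask how large an exponent can be achieved by all the phases in an open set.

The determination of $\gamma(\Phi)$ is Question 1.1 of Christ \cite{christ}. It belongs to the program of Christ, Li, Tao, and Thiele \cite{cltt}, and the concern with stability goes back to Carbery, Christ, and Wright \cite{ccw} and Phong, Stein, and Sturm \cite{pss}. Christ \cite[Section 2]{christ} shows that $\gamma(\Phi) \leq (n-1)/2$ always, with equality for $x_1x_2 + x_2x_3 + \cdots + x_{n-1}x_n$, and he observed that such high decay can be destroyed by arbitrarily small perturbations. This led Gressman and Urheim \cite{gu} to look for high decay which is stable. For integrals over hypersurfaces they obtained the sharp $L^2$ rate $\lambda^{-(d-1)/2}$. Its counterpart for \eqref{form} is H\"ormander's inequality \cite{hormander}
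\begin{equation} |I_\lambda(f_1,\ldots,f_n)| \leq C \lambda^{-\frac d2} \prod_{j=1}^n \|f_j\|_2, \label{horm} \end{equation}
valid for functions of small support when the variables can be split into two groups with nonsingular mixed Hessian. For $L^2$ functions the exponent $d/2$ can never be improved. For three functions, Christ \cite[Theorem 4.1]{christ} passed the exponent $1/2$ given by the bilinear theory, and his gain already holds on $L^2$. We know of no stable estimate for \eqref{form} which uses boundedness to do better than \eqref{horm}, and of no published upper bound below $d - 1/2$ for the exponent of such an estimate. We will see that neither end of this range is the truth, and that the reasons are arithmetic.

To state our hypothesis, suppose that $d \geq 3$ and set $\pi_j(x) := (x_j, \partial_j \Phi(x)) \in \R^2$. We first require the following.
\begin{enumerate}
\item[(N1)] For every $J \subset \{1,\ldots,n\}$ with $|J| = d$, the matrix $(\partial_i \partial_j \Phi(0))_{i \in J, j \notin J}$ is invertible.
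\end{enumerate}
Equivalently, any $d$ of the maps $\pi_j$ form a coordinate system near $0$. For $x$ near $0$ the space
\[ W_x := \bigcap_{j > d+2} \ker d\pi_j(x) \]
is then four-dimensional, and any two of $d\pi_1,\ldots,d\pi_{d+2}$ are coordinates on it. There are therefore invertible $2 \times 2$ matrices $\alpha_k(x)$ and $M_k(x)$ such that
\begin{equation} d\pi_k = \alpha_k \left( d\pi_1 + M_k \, d\pi_2 \right) \ \text{ on } W_x, \qquad k = 3,4,5. \label{relation} \end{equation}
We regard $C_4 := M_4 M_3^{-1}$ and $C_5 := M_5 M_3^{-1}$ as matrix cross-ratios. They are rational functions of the Hessian. The phase is called \textit{nondegenerate} if it satisfies (N1) and the next two conditions.
\begin{enumerate}
\item[(N2)] The matrices $C_4(0)$ and $C_5(0)$ have no common real eigenvector.
\item[(N3)] The map $(\pi_1, \pi_{d+3},\ldots,\pi_n, C_4)$ is an immersion at $0$.
\end{enumerate}
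These are open conditions on the $3$-jet of $\Phi$ at the origin. The main result is the following.

\begin{theorem} \label{mainthm}
For each $d \geq 3$ there is an $\epsilon > 0$, depending only on $d$, with the following property. If $\Phi_0$ is nondegenerate, there exist $b > 0$, $C < \infty$, and a neighborhood $\mathcal U$ of $\Phi_0$ in $C^\infty([-2b,2b]^n)$ such that
\begin{equation} |I_\lambda(f_1,\ldots,f_n)| \leq C \lambda^{-\frac d2 - \epsilon} \prod_{j=1}^n \|f_j\|_\infty \label{mainest} \end{equation}
for all $\Phi \in \mathcal U$, all $\lambda \geq 1$, and all $f_j$ supported in $[-b,b]$.
\end{theorem}

A smooth amplitude may be inserted by expanding it in plane waves. A change of variables then shows that \eqref{mainest} is also stable under perturbation of the projections $x \mapsto x_j$, as asked for in \cite{gu}. Interpolation with \eqref{horm} gives an exponent greater than $d/2$ on every $L^p$ with $p > 2$.

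Condition (N3) is the only one that involves third derivatives, and it cannot be omitted.

\begin{theorem} \label{quadthm}
Let $d \geq 2$. For almost every symmetric $n \times n$ matrix $H$, the phase $\frac12 x \cdot Hx$ satisfies $\|I_\lambda\|_b = \lambda^{-d/2 + o(1)}$ for every $b>0$, and every smooth $\Phi$ with Hessian $H$ at the origin satisfies $\gamma(\Phi) \leq 5d/6$.
\end{theorem}

\begin{theorem} \label{ceilthm}
Let $d \geq 2$. The phases with $\gamma(\Phi) \leq 3d/4$ are dense in $C^\infty([-1,1]^n)$. Moreover, every nonempty open set of $3$-jets contains the jet of a phase with $\gamma(\Phi) \leq 2d/3$.
\end{theorem}

The three theorems combine as follows. Let $\gamma_k^*$ be the supremum of those $\gamma$ for which there is a nonempty open set of $k$-jets such that $\gamma(\Phi) \geq \gamma$ whenever the $k$-jet of $\Phi$ at $0$ belongs to that set.

\begin{corollary}
For all $d \geq 3$ and $k \geq 3$,
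\[ \gamma_2^* = \frac d2 < \gamma_3^* \leq \frac{2d}{3} \quad \text{ and } \quad \gamma_3^* \leq \gamma_k^* \leq \frac{3d}{4}. \]
\end{corollary}

We do not determine $\gamma_k^*$ for $k \geq 3$, and our $\epsilon$ is not explicit. Theorem \ref{mainthm} also leaves open the case of four functions and that of an odd number of functions.

Before going on we verify that nondegenerate phases exist for all $d \geq 3$, and that for $d \geq 4$ the degenerate $3$-jets lie in a proper algebraic subset. Let $\omega$ be the area form of $\R^2$, and give $(\R^2)^n$ the product symplectic form. The map $(d\pi_j(0))_j$ carries $\R^n$ to a Lagrangian subspace $T$, and it carries $W_0$ to a four-dimensional subspace $W$ of $T \cap ((\R^2)^{d+2} \times \{0\})$. The set of all pairs $(W,T)$ of this description is a connected real analytic manifold, being a bundle of Lagrangian Grassmannians over an isotropic Grassmannian. The pairs coming from a Hessian which satisfies (N1) form the complement of a proper analytic subset, so they are dense. To realize an open property of $(C_4,C_5)$, it therefore suffices to realize it with the $d\pi_j$ replaced by linear maps $l_1,\ldots,l_{d+2} : \R^4 \to \R^2$ such that $\sum_j l_j^* \omega = 0$ and any two of the first five are coordinates. Composing $l_j$ with $g \in GL_2(\R)$ multiplies $l_j^*\omega$ by $\det g$ and at most conjugates the pair $(C_4,C_5)$. For properties invariant under conjugation, a relation $\sum_j w_j l_j^* \omega = 0$ with nonzero weights is thus enough.

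First identify $\R^4$ with $\C^2$ and take $l_1 = z_1$, $l_2 = z_2$, $l_k = z_1 + e^{2\pi i k/3} z_2$ for $k = 3,4,5$, and $l_j = 0$ for $j > 5$. Then $\sum_{k=3}^5 l_k^*\omega = 3 l_1^*\omega + 3 l_2^*\omega$ and $C_4$ is the rotation by $2\pi/3$, which gives (N2). If $d \geq 4$, we may instead choose $l_1,\ldots,l_5$ with $\det (C_4C_5 - C_5C_4) \neq 0$. The equation $\Omega \wedge \Omega = 0$ for $\Omega := \sum_{j \leq 5} w_j l_j^*\omega$ is linear in $w_5$ and has a nonzero solution for generic $w_1,\ldots,w_4$. The form $\Omega$ is then decomposable, so it equals $-l_6^*\omega$ for some $l_6$, and we take $l_j = 0$ for $j>6$. Thus $\det(C_4C_5 - C_5C_4)$ is a nonzero rational function of the Hessian, and (N2) holds wherever this function is nonzero.

In both cases $C_4(0)$ is not scalar. Fix such a Hessian, let $v_1,v_2$ be a basis of $W_0 \cap \ker d\pi_1(0)$, and let $v_1^*,v_2^*$ be linear functions on $\R^n$ dual to it. Add to the quadratic phase the cubic $\sum_i v_i^*(x) q_i(d\pi_1(0) x)$, where $q_1,q_2$ are quadratic forms on $\R^2$. Moving from $0$ to $s v_i$ adds to the Hessian that of $s \, q_i \circ d\pi_1(0)$. To first order in $s$, this applies $e^{sX_i}$ to the first component of $T$, where $X_i \in \mathfrak{sl}_2(\R)$ is the Hamiltonian matrix of $\pm q_i$. Hence $\partial_{v_i} C_4 = [X_i, C_4]$. Since $C_4(0)$ is not scalar, these two commutators can be made linearly independent. This is (N3), which therefore holds for generic cubic terms.

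The proofs draw on several earlier ideas. Phase space decompositions are used for forms of this type in \cite{christ,gu}. The principle that a product set with as many points as possible on a manifold must come from a module is that of Elekes--Szab\'o theory; see Bays and Breuillard \cite{bb}, and Raz and Zahl \cite{rz} for a discretized version in the plane. The one deep input to Theorem \ref{mainthm} is He's matrix version \cite{he} of Bourgain's sum-product theorem \cite{bourgain}. Counting wave packets is not enough by itself, because the count gives nothing beyond \eqref{horm} when the packets fill phase space. In that case we find the relevant approximate groups among the level sets of ambiguity functions. The sets behind Theorem \ref{quadthm} consist of values of integer polynomials, as in \cite{kl,bb}.

Section \ref{wpsec} collects the facts we need about wave packets and ambiguity functions, and Section \ref{spsec} puts the sum-product theorem in a convenient form. Theorem \ref{mainthm} is proved in Section \ref{proofsec}, and Theorems \ref{quadthm} and \ref{ceilthm} in Section \ref{exsec}.

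\section{Wave packets and ambiguity functions}
\label{wpsec}

Throughout, $\delta := \lambda^{-1/2}$, and $A \lesssim B$ means $A \leq CB$ with $C$ independent of $\lambda$. Much of the argument takes place along a sequence of parameters $\lambda \to \infty$, on which all other objects may depend. In that setting $A \lessapprox B$ means $A \leq \lambda^{o(1)} B$, uniformly in any auxiliary variables, and $A \approx B$ means $A \lessapprox B \lessapprox A$. A quantity is \textit{negligible} if it is $O(\lambda^{-N})$ for every $N$. We write $\eta$ for a positive sequence which tends to zero slowly enough that rapidly decreasing tails cut off at $\lambda^\eta$ are negligible.

Given a real $\chi \in C_c^\infty((-1,1))$ and a point $p = (x_p,\xi_p) \in \R^2$, define
\[ \varphi_p(x) := \delta^{-\frac12} \chi \left( \frac{x - x_p}{\delta} \right) e^{-i \lambda \xi_p (x - x_p)}. \]
If $p_j = (x_j,\xi_j)$ for $j = 1,\ldots,n$, a change of variables gives
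\begin{equation} I_\lambda(\varphi_{p_1},\ldots,\varphi_{p_n}) = \delta^d e^{i\lambda\Phi(x)} \int e^{i \delta^{-1} (\nabla\Phi(x) - \xi) \cdot s} e^{i \Psi(s)} \prod_{j=1}^n \chi(s_j) \, ds, \label{exact} \end{equation}
where $\Psi(s) := \lambda ( \Phi(x + \delta s) - \Phi(x) - \delta s \cdot \nabla \Phi(x))$. This function is $O(|s|^2)$, and its derivatives are bounded in terms of those of $\Phi$. Integration by parts yields
\begin{equation} |I_\lambda(\varphi_{p_1},\ldots,\varphi_{p_n})| \leq C_N \delta^d \left( 1 + \delta^{-1} |\xi - \nabla\Phi(x)| \right)^{-N}, \label{kernel} \end{equation}
with $C_N$ bounded by a polynomial in $\|\Phi\|_{C^{N+2}}$.

Until Section \ref{exsec} we fix $\chi$ with $2\pi \sum_{k \in \Z} \chi(x-k)^2 = 1$. By Fourier series, $\{\varphi_p\}_{p \in \delta\Z^2}$ is then a Parseval frame. In particular $f = \sum_p \langle f,\varphi_p \rangle \varphi_p$, and $\|\sum_p c(p) \varphi_p\|_2^2 \leq \sum_p |c(p)|^2$ for any coefficients. Moreover, for any interval $I$ of length at least $\delta$,
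\begin{equation} \sum_{p \, : \, x_p \in I} |\langle f,\varphi_p\rangle|^2 \lesssim |I| \, \|f\|_\infty^2. \label{column} \end{equation}
This is the only way in which boundedness of the $f_j$ will be used.

Let $\cN_s(X)$ be the number of dyadic cubes of side $s$ which meet $X$, where $s$ is rounded to a power of two when necessary. A finite set $P \subset \delta \Z^2$ is \textit{uniform} if, for $\delta \leq s \leq 1$, each dyadic square of side $s$ meeting $P$ contains $\approx |P|/\cN_s(P)$ of its points.

\begin{lemma} \label{uniflemma}
Any $P \subset \delta\Z^2$ with $|P| \leq \lambda^2$ is a disjoint union of $\lessapprox 1$ uniform sets.
\end{lemma}
\begin{proof}
Let $m := \lceil (\log \lambda)^{1/2} \rceil$ and consider the $O(m)$ scales $2^{-im}$ in $[\delta,1]$. Working from the finest to the coarsest, sort the squares at each scale by the dyadic size of the number of surviving points they contain, and keep only the class containing the most points. Each step removes whole squares of all finer scales, so it does not disturb the earlier steps. The final set is uniform, since consecutive scales differ by the factor $2^m \lessapprox 1$. It contains a proportion $(\log\lambda)^{-O(m)} \gtrapprox 1$ of $P$. Removing it and repeating exhausts $P$ in $\lessapprox 1$ steps.
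\end{proof}

The ambiguity function of $g, g' \in L^2(\R)$ is
\[ A(g,g')(s,\zeta) := \int g(x + s/2) \overline{g'(x - s/2)} e^{i \zeta x} dx, \qquad Ag := A(g,g). \]
It is bounded by $\|g\|_2 \|g'\|_2$, and Plancherel's theorem gives Moyal's identity
\begin{equation} \langle A(g_1,g_1'), A(g_2,g_2') \rangle = 2\pi \langle g_1,g_2 \rangle \overline{\langle g_1',g_2' \rangle}. \label{moyal} \end{equation}
Modulating $g$ does not change $|Ag|$. The next lemma explains the role of the space $W_x$.

\begin{lemma} \label{cslemma}
Suppose that $\frac12 x \cdot Hx$ satisfies \textup{(N1)}. Let $l_j v := (v_j,(Hv)_j)$ and $W := \bigcap_{j > d+2} \ker l_j$. For all $g_j \in C_c^\infty(\R)$,
\[ \left| \int e^{\frac i2 x \cdot Hx} \prod_{j=1}^n g_j(x_j) \, dx \right|^2 \leq C \prod_{j > d+2} \|g_j\|_2^2 \int_W \prod_{j \leq d+2} |Ag_j(l_j v)| \, dv, \]
where $C$ is bounded by a polynomial in the norms of the inverses of the matrices in \textup{(N1)}.
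\end{lemma}
\begin{proof}
Write $x = (x',x'') \in \R^{d+2} \times \R^{d-2}$ and apply Cauchy--Schwarz in $x''$. Expand the square, calling the two copies of $x'$ by the names $x' \pm v'/2$, and put $v := (v',0)$. The difference of the two phases is $x \cdot Hv$. After integration in $x'$, the left-hand side is therefore at most $\prod_{j>d+2}\|g_j\|_2^2$ times
\[ \int \left[ \int e^{i x'' \cdot (Hv)''} \prod_{j \leq d+2} Ag_j(l_j v) \, dv' \right] dx''. \]
The product is smooth and compactly supported in $v'$. By Fourier inversion, this expression is $(2\pi)^{d-2}$ times the integral of the product over $\{(Hv)'' = 0\} = W$, divided by the Jacobian of $v' \mapsto (Hv)''$. The matrix of that map contains $d-2$ rows of one of the matrices in (N1), which bounds the Jacobian from below.
\end{proof}

We also need to know that if a function is spread out in phase space, then so are the level sets of its ambiguity function. From now on $\ell > 0$ and $0 < \kappa \leq 1$ are independent of $\lambda$, and
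\[ R := \lambda^\ell, \qquad h := R^{-2}. \]
A set $S \subset h\Z^2$ is called \textit{$K$-thin} if it lies in $B(0,\lambda^{o(1)})$ and
\begin{equation} |S \cap B(z,s)| \lessapprox s^{\frac\kappa2} K \quad \text{ for all } z \in \R^2 \text{ and } h \leq s \leq 1. \label{thin} \end{equation}
In particular $|S| \lessapprox K$. Since $R^{-\kappa} = h^{\kappa/2}$, the bound \eqref{thin} follows if $|S \cap B(z,s)| \lessapprox s^\kappa K$ for $R^{-1} \leq s \leq 1$.

\begin{lemma} \label{levellemma}
Let $g(x) = \sum_w c_w \chi(x - w_1) e^{-i w_2 x}$, where $w$ ranges over the points of a translate of $\Z^2$ with $|w| \lesssim R$. Assume that
\begin{equation} \sum_{w \in B(z,sR)} |c_w|^2 \lessapprox s^\kappa \quad \text{ for all } z \in \R^2 \text{ and } R^{-1} \leq s \leq 1. \label{spread} \end{equation}
Given $\tau \approx 1$, let $S(g)$ be the set of $z \in h\Z^2$ such that the square $R(z + [0,h)^2)$ meets $\{ |Ag| \geq \tau \}$. Then $S(g)$ is $h^{-1}$-thin.
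\end{lemma}
\begin{proof}
By Bessel's inequality, $\|g\|_2 \lessapprox 1$ and $\|xg\|_2 + \|\partial_x g\|_2 \lessapprox R$. It follows that $|\nabla Ag| \lessapprox R$ and $|\zeta Ag(s,\zeta)| \lessapprox R$. As $Ag(s,\zeta)$ vanishes unless $|s| \lesssim R$, the set $S(g)$ lies in $B(0,\lambda^{o(1)})$. The squares in question have side $R^{-1}$, and each contains the center of a disc of radius $\approx R^{-1}$ on which $|Ag| \geq \tau/2$. Hence, for $R^{-1} \leq s \leq 1$,
\[ |S(g) \cap B(z,s)| \lessapprox R^2 \int_{B} |Ag|^2, \qquad B := B(Rz,4sR). \]
Split $g = \sum_q g_q$ by sorting the points $w$ into squares $q$ of side $\lambda^\eta sR$. The ambiguity function of the terms indexed by $w$ and $w'$ decays rapidly away from $w - w'$. Thus for each $q$ there are only $O(1)$ squares $q'$ for which $A(g_q,g_{q'})$ is not negligible on $B$. Likewise $\langle g_{q_1},g_{q_2} \rangle$ is negligible unless $q_1$ and $q_2$ are equal or adjacent. Applying \eqref{moyal} to the sum of the relevant terms gives, up to a negligible error,
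\[ \int_B |Ag|^2 \lesssim \max_{q'} \|g_{q'}\|_2^2 \sum_q \|g_q\|_2^2 \lessapprox s^\kappa. \qedhere \]
\end{proof}

\section{Sums and products}
\label{spsec}

We use the following result on linear actions, stated here in dimension two.

\begin{hethm}[He \cite{he}]
Given $\kappa' > 0$ and $\sigma < 2$, there is an $\epsilon' > 0$ such that the following holds for all sufficiently small $h > 0$. Let $\mathcal C$ be a set of real $2 \times 2$ matrices and let $X \subset \R^2$, both contained in the ball of radius $h^{-\epsilon'}$ about the origin. Assume that
\begin{itemize}
\item $\cN_s(\mathcal C) \geq h^{\epsilon'} s^{-\kappa'}$ and $\cN_s(X) \geq h^{\epsilon'} s^{-\kappa'}$ for all $s \geq h$;
\item $\cN_h(X) \leq h^{-\sigma-\epsilon'}$;
\item for each unit vector $v$ there is a $C \in \mathcal C$ with $\operatorname{dist}(Cv,\R v) \geq h^{\epsilon'}$.
\end{itemize}
Then $\cN_h(X+X) + \max_{C \in \mathcal C} \cN_h(X + CX) \geq h^{-\epsilon'} \cN_h(X)$.
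\end{hethm}

Two standard facts from additive combinatorics will also be needed; see \cite[Chapters 2 and 6]{tv}. The first is Ruzsa's sum triangle inequality, which after rounding to $h\Z^2$ reads
\begin{equation} \cN_h(X + Z) \, \cN_h(Y) \lesssim \cN_h(X+Y) \, \cN_h(Y+Z). \label{ruzsa} \end{equation}
The second is the graph lemma behind the Balog--Szemer\'edi--Gowers theorem. If a bipartite graph has $\lessapprox K$ vertices and $\gtrapprox K^2$ edges, then there are sets $X$ and $Y$ of $\gtrapprox K$ vertices, one on each side, such that every pair in $X \times Y$ is joined by $\gtrapprox K^2$ walks of length three.

\begin{proposition} \label{spprop}
Let $1 \leq K \leq h^{-1}$, let $S$ be $K$-thin, and let $E$ be a nonempty finite set. For each $e \in E$ let $S_e \subset h\Z^2$ and $G_e \subset S \times S_e$ satisfy $|S_e| \lessapprox K$ and $|G_e| \gtrapprox K^2$. Let $M_{3,e}, M_{4,e}, M_{5,e}$ be matrices with $\|M_{k,e}^{\pm1}\| \lessapprox 1$, and put $C_{k,e} := M_{k,e}M_{3,e}^{-1}$. The following three statements cannot all hold along a sequence $\lambda \to \infty$.
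\begin{enumerate}
\item[(a)] $\cN_h(\{ z + M_{k,e} z' : (z,z') \in G_e \}) \lessapprox K$ for all $e$ and $k = 3,4,5$.
\item[(b)] $\max_{k=4,5} \operatorname{dist}(C_{k,e}v,\R v) \gtrapprox 1$ for all $e$ and all unit vectors $v$.
\item[(c)] For $h \leq s \leq 1$, each ball of radius $s$ contains $C_{4,e}$ for $\lessapprox s|E|$ indices $e$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that they do. Write $X \sim Y$ when $\cN_h(X) \gtrapprox K$, $\cN_h(Y) \gtrapprox K$, and $\cN_h(X+Y) \lessapprox K$. This relation is symmetric, it is transitive by \eqref{ruzsa}, and it is preserved by matrices $M$ with $\|M^{\pm1}\| \lessapprox 1$.

Apply the graph lemma to $G_e$ to obtain $X_e \subset S$ and $Y_e \subset S_e$, and let $M = M_{k,e}$. A walk $x,y',x',y$ gives
\[ x + My = (x + My') - (x' + My') + (x' + My). \]
By (a), each of the three terms on the right lies in one of $\lessapprox K$ squares of side $h$. Given $x$ and $y$, the three squares determine the walk up to $\lessapprox 1$ choices. Each point of $X_e + MY_e$ thus accounts for $\gtrapprox K^2$ of the $\lessapprox K^3$ triples of squares, while a triple determines that point to within $O(h)$. Consequently $X_e \sim M_{k,e}Y_e$ for $k = 3,4,5$. It follows that $X_e \sim X_e$, and applying $C_{k,e}$ to the relation with $k=3$ gives $C_{k,e}X_e \sim M_{k,e}Y_e \sim X_e$.

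Each $X_e$ occupies a proportion $\gtrapprox 1$ of the same set $S$. By Cauchy--Schwarz, one of these sets, say $X$, satisfies $|X \cap X_e| \gtrapprox K$ for all $e$ in some $E' \subset E$ with $|E'| \gtrapprox |E|$. For such $e$ we have $X \sim X \cap X_e \sim X_e$, and hence
\[ C_{k,e} X \sim C_{k,e} X_e \sim X_e \sim X. \]
Let $\mathcal C := \{ C_{k,e} : e \in E', \ k = 4,5 \}$. By (c), $\cN_s(\mathcal C) \gtrapprox s^{-1}$, and by \eqref{thin}, $\cN_s(X) \gtrapprox s^{-\kappa/2}$ and $\cN_h(X) \lessapprox h^{-1}$. Together with (b), this verifies the hypotheses of He's theorem with $\kappa' = \kappa/2$ and $\sigma = 1$ once $\lambda$ is large. Its conclusion contradicts the relations $X \sim X$ and $X \sim CX$ for $C \in \mathcal C$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}
\label{proofsec}

\subsection{Near-extremizers and a good range of scales}

Suppose that the theorem is false for some $d \geq 3$. For each positive integer $\nu$ there is then a nondegenerate phase for which it fails with $\epsilon = 1/\nu$. Choose $b \leq 1$ and a $C^{\nu+4}$-ball about this phase so small that, for all $\Phi$ in the ball, the following hold on $[-2b,2b]^n$ with constants depending only on $\nu$:
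\begin{itemize}
\item the maps $(\pi_j)_{j \in J}$ with $|J| = d$, and the map in (N3), are bi-Lipschitz;
\item the matrices $\alpha_k$, $M_k$, and those in (N1) are bounded and have bounded inverses;
\item $\max_{k=4,5} \operatorname{dist}(C_k v,\R v)$ is bounded below for unit vectors $v$;
\item the inequality \eqref{horm} holds for functions supported in $[-3b/2,3b/2]$.
\end{itemize}
Since \eqref{mainest} fails on this ball for every constant $C$, it fails with arbitrarily large $\lambda$. We can therefore select a sequence of parameters $\lambda \to \infty$, phases $\Phi$, and functions $|f_j| \leq 1$ such that $|I_\lambda(f_1,\ldots,f_n)| \gtrapprox \delta^d$, while $b^{-1}$, all the constants above, and each fixed $C^N$ norm of $\Phi$ are $\lessapprox 1$.

Expand each $f_j$ in wave packets. By \eqref{kernel}, we may discard the packets with $|\xi_p| > 1 + \sup|\nabla\Phi|$ and those whose coefficients are smaller than $\lambda^{-10d}$. Sort the others by the dyadic size of their coefficients and apply Lemma \ref{uniflemma}. By multilinearity there are uniform sets $P_j$, on which $|\langle f_j,\varphi_p\rangle|$ is comparable to a number $w_j$, such that the functions $F_j := \sum_{p \in P_j} \langle f_j,\varphi_p \rangle \varphi_p$ satisfy
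\begin{equation} |I_\lambda(F_1,\ldots,F_n)| \gtrapprox \delta^d. \label{large} \end{equation}
Let $\Gamma$ be the set of tuples $p = ((x_j,\xi_j))_j \in \prod_j P_j$ with $|\xi - \nabla\Phi(x)| \leq \lambda^\eta\delta$, and write $x = x(p)$. Tuples outside $\Gamma$ contribute negligibly. For $s \geq \delta$, let $\Gamma_s$ be the set of $n$-tuples of dyadic squares of side $s$ whose product meets $\Gamma$. For $p \in \Gamma$ we have $|\pi_j(x(p)) - p_j| \lessapprox \delta$. By the bi-Lipschitz property,
\begin{equation} \text{any $d$ entries of an element of $\Gamma$ or $\Gamma_s$ determine it up to $\lessapprox 1$ choices.} \label{determine} \end{equation}

The assumption \eqref{large} forces all the evident inequalities to be nearly equalities. By \eqref{column} we have $w_j^2|P_j| \lessapprox 1$, by \eqref{kernel} and \eqref{large} we have $|\Gamma| \prod_j w_j \gtrapprox 1$, and by \eqref{determine} we have $|\Gamma| \lessapprox \prod_{j \in J}|P_j|$ whenever $|J| = d$. Using the last bound for both $J$ and its complement, we conclude that
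\[ w_j^2 |P_j| \approx 1, \qquad |\Gamma| \approx \prod_{j \in J} |P_j|. \]
By uniformity and \eqref{determine}, each element of $\Gamma_s$ contains $\lessapprox \prod_{j \in J} (|P_j|/\cN_s(P_j))$ elements of $\Gamma$. This bounds $|\Gamma_s|$ from below, and \eqref{determine} bounds it from above, with the result that $|\Gamma_s| \approx \prod_{j \in J} \cN_s(P_j)$ for every $J$. Comparing sets $J$ which differ in one element, we see that $N(s) := \cN_s(P_1)$ satisfies
\begin{equation} \cN_s(P_j) \approx N(s), \qquad |\Gamma_s| \approx N(s)^d \qquad (\delta \leq s \leq 1). \label{same} \end{equation}
Moreover \eqref{column} now gives
\begin{equation} |P_j \cap B(z,s)| \lessapprox s |P_j| \qquad (\delta \leq s \leq 1). \label{frostman} \end{equation}

Pass to a subsequence along which $\log N(\lambda^{-\sigma})/\log\lambda$ converges uniformly on $[0,1/2]$ to a function $\beta(\sigma)$. It is nondecreasing and $2$-Lipschitz, it vanishes at $0$, and $\beta(\sigma) \geq \sigma$ by \eqref{frostman}. Let $\sigma_*$ be the first point at which $\beta$ attains its maximum. Then $1/4 \leq \sigma_* \leq 1/2$. Choose $\sigma_1 < \sigma_*$ with $\sigma_* - \sigma_1 < 1/20$, and if $\sigma_* < 1/2$, require also that $\sigma_* - \sigma_1 < 1/2 - \sigma_*$. Let $2\kappa > 0$ be the average slope of $\beta$ on $[\sigma_1,\sigma_*]$, and let $\sigma_0$ minimize $\beta(\sigma) - \kappa\sigma$ on that interval. Then $\sigma_0 < \sigma_*$. We set
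\[ \ell := \sigma_* - \sigma_0, \qquad r := \lambda^{-\sigma_0}, \qquad N := N(r), \]
with $r$ rounded to a power of two and $R = \lambda^\ell$, $h = R^{-2}$ as before. Note that $r \leq h$. By uniformity and the choice of $\sigma_0$,
\begin{equation} |P_j \cap B(z,sr)| \lessapprox s^\kappa |P_j| / N \qquad (R^{-1} \leq s \leq 1). \label{window} \end{equation}

\subsection{Approximate linear relations}

For each $Q = (Q_1,\ldots,Q_n) \in \Gamma_r$, fix a point $y_Q := x(p)$ with $p \in \Gamma \cap \prod_j Q_j$. The essential feature of the next statement is that each set $S_j$ depends on a single square, whereas the matrices depend on the whole tuple.

\begin{proposition} \label{relprop}
There exist a number $K \in [1,h^{-1}]$, a set $E_0 \subset \Gamma_r$ with $|E_0| \gtrapprox N^d$, and $K$-thin sets $S_1(Q_1)$ and $S_2(Q_2)$, depending only on the indicated squares, with the following property. For each $Q \in E_0$ there is a set $G_Q \subset S_1(Q_1) \times S_2(Q_2)$ with $|G_Q| \gtrapprox K^2$ and
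\begin{equation} \cN_h \left( \{ z + M_k(y_Q) z' : (z,z') \in G_Q \} \right) \lessapprox K, \qquad k = 3,4,5. \label{fewsums} \end{equation}
\end{proposition}
\begin{proof}
Suppose first that $\sigma_* < 1/2$, so that $rh \geq \delta$. Let $K := \lambda^{\beta(\sigma_*) - \beta(\sigma_0)}$. Then $K \leq h^{-1}$ and $K \approx |P_j|/N$. To define $S_j(Q_j)$, rescale $Q_j$ to the unit square and round the images of the points of $P_j \cap Q_j$ to $h\Z^2$. This set is $K$-thin by \eqref{window}. Since $\beta$ is constant beyond $\sigma_*$, the rounding identifies $\lessapprox 1$ points at a time.

Each $Q \in \Gamma_r$ contains $\lessapprox K^d$ elements of $\Gamma$, while $|\Gamma| \approx K^d|\Gamma_r|$. Hence the set $E_0$ of those $Q$ which contain $\gtrapprox K^d$ elements has $\gtrapprox N^d$ members. Fix $Q \in E_0$ and put $y := y_Q$. By pigeonholing, $\gtrapprox K^2$ elements $p$ of $\Gamma$ in $Q$ share the same entries $p_{d+3},\ldots,p_n$. Let $G_Q$ consist of the rescaled and rounded pairs $(p_1,p_2)$ coming from these elements. By \eqref{determine}, $|G_Q| \gtrapprox K^2$. If $p$ and $p^0$ are two such elements, then $x(p)$ and $x(p^0)$ are at distance $\lessapprox r$ from $y$. Since $\delta + r^2 \lesssim rh$, Taylor's theorem gives
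\[ \left| p_j - p_j^0 - d\pi_j(y) (x(p) - x(p^0)) \right| \lessapprox rh \]
for all $j$. The cases $j > d+2$ show that $x(p) - x(p^0)$ is at distance $\lessapprox rh$ from $W_y$. Therefore \eqref{relation} implies
\[ \left| (p_1 - p_1^0) + M_k(y)(p_2 - p_2^0) - \alpha_k(y)^{-1}(p_k - p_k^0) \right| \lessapprox rh. \]
As $p_k$ takes $\lessapprox K$ values, \eqref{fewsums} follows.

Suppose now that $\sigma_* = 1/2$, so that $r$ is comparable to $R\delta$. Let $K := h^{-1}$. Write $F_{j,Q_j}$ for the part of $F_j$ coming from $P_j \cap Q_j$, so that $\|F_{j,Q_j}\|_2^2 \lessapprox N^{-1}$. Up to a negligible error, $I_\lambda(F_1,\ldots,F_n)$ is the sum over $Q \in \Gamma_r$ of
\[ I_Q := I_\lambda(F_{1,Q_1},\ldots,F_{n,Q_n}), \]
and $|I_Q| \lessapprox \delta^d N^{-d}$ by \eqref{horm}. By \eqref{large} and \eqref{same}, there is a set $E_0$ of $\gtrapprox N^d$ tuples for which $|I_Q| \gtrapprox \delta^d N^{-d}$. If $(a_j,\theta_j)$ is the center of $Q_j$, put
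\[ g_j(x) := (N\delta)^{\frac12} e^{i\theta_j x/\delta} F_{j,Q_j}(a_j + \delta x). \]
This function depends only on $j$ and $Q_j$. It is of the form considered in Lemma \ref{levellemma}, and \eqref{spread} follows from \eqref{window}.

Fix $Q \in E_0$, put $y := y_Q$, and let $H$ be the Hessian of $\Phi$ at $y$. The integrand of $I_Q$ is supported within $O(r)$ of $y$, and $\lambda r^3 \leq \lambda^{-1/4}$. Let $\Phi_y$ be the second-order Taylor polynomial of $\Phi$ at $y$. The product of $e^{i\lambda(\Phi - \Phi_y)}$ with a cutoff at scale $r$ is then a superposition of plane waves of total mass $O(1)$. Selecting one plane wave and rescaling, we find a $\zeta \in \R^n$ such that
\[ \left| \int e^{\frac i2 x \cdot Hx} \prod_{j=1}^n e^{i\zeta_jx_j} g_j(x_j) \, dx \right| \gtrapprox 1. \]
With $l_j := d\pi_j(y)$, Lemma \ref{cslemma} gives
\begin{equation} \int_{W_y} \prod_{j \leq d+2} |Ag_j(l_jv)| \, dv \gtrapprox 1. \label{amblarge} \end{equation}
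Each $Ag_j$ has $L^2$ and $L^\infty$ norm $\lessapprox 1$, and any two of these $l_j$ are coordinates on $W_y$. By Cauchy--Schwarz, the product of any four of the factors in \eqref{amblarge} has integral $\lessapprox 1$. There are at least five factors, so the region where a given factor is less than $\tau$ contributes $\lessapprox \tau$. For a suitable $\tau \approx 1$, independent of $Q$, the set
\[ \Sigma := \{ v \in W_y : |Ag_j(l_jv)| \geq \tau \text{ for } j = 1,\ldots,5 \} \]
consequently has measure $\gtrapprox 1$.

Let $S_j(Q_j) := S(g_j)$ for $j \leq 5$. These sets are $K$-thin by Lemma \ref{levellemma}. Let $G_Q$ be the set obtained by rounding the points $R^{-1}(l_1v,l_2v)$, $v \in \Sigma$, down to $h\Z^4$. These points fill a set of measure $\gtrapprox R^{-4}$, so $|G_Q| \gtrapprox R^{-4}h^{-4} = K^2$. By \eqref{relation}, if $(z,z') \in G_Q$, then $z + M_k(y)z'$ is at distance $\lessapprox h$ from $\alpha_k(y)^{-1}S_k(Q_k)$. This proves \eqref{fewsums}.
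\end{proof}

To finish the proof of Theorem \ref{mainthm}, note that there are $\lessapprox N^{d-1}$ possibilities for $(Q_1,Q_{d+3},\ldots,Q_n)$. One of them is shared by a set $E \subset E_0$ with $|E| \gtrapprox N$. We apply Proposition \ref{spprop} with $S = S_1(Q_1)$, $S_Q = S_2(Q_2)$, and $M_{k,Q} = M_k(y_Q)$. Statement (a) is \eqref{fewsums}, and (b) is the quantitative form of (N2) arranged at the outset.

For (c), consider the tuples $Q \in E$ for which $C_4(y_Q)$ lies in a given ball of radius $s \geq h \geq r$. On these tuples every component of the map in (N3), evaluated at $y_Q$, varies by $\lessapprox s$. That map is bi-Lipschitz, so the points $y_Q$, and with them the squares $Q_2$, lie in a ball of radius $\lessapprox s$. By \eqref{frostman} and uniformity there are $\lessapprox sN$ such squares, and by \eqref{determine} each occurs in $\lessapprox 1$ elements of $E$. Thus (c) holds as well. This contradicts Proposition \ref{spprop} and proves the theorem.

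\section{Proofs of Theorems \ref{quadthm} and \ref{ceilthm}}
\label{exsec}

\subsection{Sheared arithmetic sets}

A Cartesian product in phase space has many points above each position, so the sum of the corresponding wave packets is far from bounded. An irrational shear separates these points without changing the number of stationary tuples. In this section the phase is fixed.

Let $P$ be a real polynomial on $\R^n$ with no constant or linear terms, and let $t \in \R$ be such that $I - t\nabla^2P(0)$ is invertible. Define a phase near the origin by
\begin{equation} \Phi(u - t\nabla P(u)) := P(u) - \frac t2 |\nabla P(u)|^2. \label{shear} \end{equation}
Differentiating shows that $\nabla\Phi(u - t\nabla P(u)) = \nabla P(u)$. In other words, the shear $(u,\xi) \mapsto (u - t\xi,\xi)$ carries the graph of $\nabla P$ to the graph of $\nabla\Phi$.

\begin{lemma} \label{lowerlemma}
Fix $\theta > 0$ and $\mu \in \R$. Suppose that along a sequence $\lambda \to \infty$ there are nonempty sets $U,\Xi \subset [-o(1),o(1)]$, each with at most $\lambda$ elements, and a number $m$, such that:
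\begin{enumerate}
\item[(i)] $\Xi$ is $\lambda^\theta\delta$-separated, and for each $u \in U^n$ there is a $\xi(u) \in \Xi^n$ with $|\xi(u) - \nabla P(u)| = o(\delta)$;
\item[(ii)] $\lambda(P(u) - \mu \, u \cdot \xi(u)) \in 2\pi\Z + o(1)$ for each $u \in U^n$;
\item[(iii)] each interval of length $\delta$ contains $u - t\xi$ for at most $m$ pairs $(u,\xi) \in U \times \Xi$.
\end{enumerate}
Then for each $b > 0$, $\|I_\lambda\|_b \gtrsim (\delta|U|/m)^n$ for all large $\lambda$ in the sequence.
\end{lemma}
\begin{proof}
Define the wave packets with a nonzero $\chi \geq 0$ supported in $[-c,c]$, where $c$ is a small constant, and put
\[ f := \delta^{\frac12} \sum_{(u,\xi) \in U \times \Xi} e^{i\lambda(t\xi^2/2 - \mu u\xi)} \varphi_{(u - t\xi,\xi)}. \]
By (iii), $|f| \lesssim m$, and $f$ is supported in $[-b,b]$ for large $\lambda$. Expand $I_\lambda(f,\ldots,f)$ as a sum over $(u,\xi) \in U^n \times \Xi^n$, and let $x := u - t\xi$. Since the shear is bi-Lipschitz and matches the two graphs, $|\xi - \nabla\Phi(x)|$ is comparable to $|\xi - \nabla P(u)|$. By (i) and \eqref{kernel}, the terms with $\xi \neq \xi(u)$ have negligible sum.

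If $\xi = \xi(u)$, let $e := \xi - \nabla P(u) = o(\delta)$. Taylor expansion about $u - t\nabla P(u)$ gives
\[ \Phi(x) = P(u) - \frac t2|\nabla P(u)|^2 - t\nabla P(u) \cdot e + O(|e|^2) = P(u) - \frac t2|\xi|^2 + o(\lambda^{-1}). \]
By \eqref{exact} and (ii), the corresponding term is $\delta^n$ times the integral of $\prod_j \chi(s_j)$ against a unimodular function whose argument is $O(c^2) + o(1)$. Its real part is thus $\gtrsim \delta^n$, and there are $|U|^n$ such terms.
\end{proof}

\subsection{Quadratic phases}

We now prove Theorem \ref{quadthm}. The upper bound on $\|I_\lambda\|_b$ follows from \eqref{horm}, which for a quadratic phase satisfying (N1) is just Plancherel's theorem. For the lower bound, take $P(u) = \frac12 u \cdot Su$ with $S$ symmetric. Then \eqref{shear} is the quadratic phase with Hessian $H = S(I - tS)^{-1}$.

We use the theorem of Kleinbock and Margulis \cite{km} in the following form. If $\psi_1 = 1,\psi_2,\ldots,\psi_D$ are linearly independent real polynomials on a Euclidean space, then at almost every point there is a $c > 0$ such that $|\sum_i a_i\psi_i| \geq c|a|^{-D}$ for all nonzero $a \in \Z^D$. (Their theorem allows any exponent greater than $D - 1$.) Let $D_k$ be the number of monomials of degree at most $k$ in the entries $S_{ij}$, $i \leq j$. It follows that for almost every $(S,t)$, and for every $k$,
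\begin{equation} |Q_1(S) - tQ_2(S)| \gtrsim L^{-2D_{k+1}} \label{dioph} \end{equation}
whenever $Q_1,Q_2$ are integer polynomials, not both zero, of degree at most $k+1$ and with coefficients at most $2nL$ in modulus. By Fubini's theorem we may fix a $t \neq 0$ for which this holds for almost every $S$. The map $S \mapsto H$ is a diffeomorphism between open sets of full measure, so almost every $H$ arises from such an $S$.

Fix $k$. Given a large $\lambda$, choose an integer $L$ such that $L^{-2D_{k+1}-3}$ is comparable to $\delta$. Let $U$ consist of the numbers $L^{-2}Q(S)$, where $Q$ is an integer polynomial of degree at most $k$ with coefficients at most $L$ in modulus. Define $\Xi$ in the same way, with $k+1$ and $nL$ as the bounds on the degree and the coefficients. Then $\xi(u) := Su$ lies in $\Xi^n$ for every $u \in U^n$, and (ii) holds exactly with $\mu = 1/2$. By \eqref{dioph}, distinct pairs of polynomials give values of $u - t\xi$ which differ by $\gtrsim L\delta$. This gives (i), gives (iii) with $m = 1$, and shows that $|U| \geq L^{D_k}$. By Lemma \ref{lowerlemma},
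\[ \|I_\lambda\|_b \gtrsim \delta^{n(1 - D_k/(2D_{k+1}+3))}. \]
Since $D_k$ is a nonconstant polynomial in $k$, the exponent of $\delta$ tends to $n/2 = d$ as $k \to \infty$. This proves the first assertion.

For the second, let $\Phi$ have such a Hessian $H$ at the origin, write $I^H_\lambda$ for the form with phase $\frac12 x \cdot Hx$, and put $r := \lambda^{-1/3}$. On $[-r,r]^n$, the function $e^{i\lambda(x \cdot Hx/2 - \Phi(x))}$ is a superposition of plane waves of bounded total mass. Plane waves can be absorbed into the $f_j$, so
\[ \|I_\lambda\|_b \gtrsim \|I^H_\lambda\|_r = r^n \|I^H_{\lambda r^2}\|_1 = \lambda^{-\frac{2d}{3} - \frac d6 + o(1)}. \]
Hence $\gamma(\Phi) \leq 5d/6$.

\subsection{General phases}

Finally we prove Theorem \ref{ceilthm}. Let $P$ have rational coefficients with common denominator $D$, and let $t$ be a small nonzero rational multiple of $\sqrt2$. As $t \to 0$, the phase \eqref{shear} converges to $P$ in $C^\infty([-1,1]^n)$. Affine terms do not affect $\gamma$. It therefore suffices to show that \eqref{shear} has $\gamma(\Phi) \leq 3d/4$, and $\gamma(\Phi) \leq 2d/3$ when $P$ has degree at most three. Since $t/D$ is a quadratic irrational,
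\begin{equation} |a - ta'/D| \gtrsim (1 + |a|)^{-1} \quad \text{ for all nonzero } (a,a') \in \Z^2. \label{badly} \end{equation}

Fix an integer $k \geq 2$, and let $L$ tend to infinity through the integers. Put
\[ q := L^{2k+3}, \qquad \lambda := 2\pi D L q^{2k}, \]
so that $\delta$ is comparable to $L^{-1/2}q^{-k}$. With integer digits $a_i,a_i'$ and a large constant $C = C(P,k)$, define
\[ U := \left\{ \sum_{i=1}^k a_iq^{-i} : |a_i| \leq L^i \right\}, \qquad \Xi := \left\{ \frac1D \sum_{i=1}^k a_i'q^{-i} : |a_i'| \leq CL^i \right\}. \]
The reason for this choice is that the bound $O(L^i)$ on the $i$-th digit is preserved by multiplication. For $u \in U^n$, both $DP(u)$ and $D\partial_jP(u)$ are polynomials in $q^{-1}$ of bounded degree without constant term, in which the coefficient of $q^{-i}$ is an integer of size $O(L^i)$.

Let $\xi(u)$ be obtained from $\nabla P(u)$ by dropping the terms with $i > k$. The error is $O(L^{k+1}q^{-k-1}) = o(\delta)$, and $\Xi$ is $D^{-1}q^{-k}$-separated, so (i) holds. The terms of $\lambda P(u)$ with $i \leq 2k$ lie in $2\pi\Z$, and the others sum to $O(L^{2k+2}/q) = o(1)$, so (ii) holds with $\mu = 0$. If the digits of two pairs in $U \times \Xi$ first differ at a place $i < k$, then by \eqref{badly} their values of $u - t\xi$ differ by at least
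\[ cL^{-k}q^{-i} - O(L^kq^{-i-1}) \gtrsim L^{-k}q^{1-k}, \]
which is much larger than $\delta$. Thus (iii) holds with $m \lesssim L^{2k}$, the number of choices for the last two digits. Since $|U| \geq L^{k(k+1)/2}$ and $\lambda$ is comparable to $L^{4k^2+6k+1}$, we have $|U|/m \geq \lambda^{1/8 - O(1/k)}$. Lemma \ref{lowerlemma} applies for every $k$, and so
\[ \gamma(\Phi) \leq n\left( \frac12 - \frac18 \right) = \frac{3d}{4}. \]

If $P$ has degree at most three, take instead $q := L^{3k+2}$, $|a_i| \leq L^k$, and $|a_i'| \leq CL^{2k}$, with the same formula for $\lambda$. The coefficients of $D\partial_jP(u)$ and $DP(u)$ are now $O(L^{2k})$ and $O(L^{3k})$, respectively. The error in (i) is $O(L^{2k}q^{-k-1}) = o(\delta)$, and the error in (ii) is $O(L^{3k+1}/q) = o(1)$. The separation in (iii) is $cL^{-k}q^{-i} - O(L^{2k}q^{-i-1}) \gtrsim L^{-k}q^{1-k}$, so that $m \lesssim L^{3k}$. Since $|U| \geq L^{k^2}$ and $\lambda$ is comparable to $L^{6k^2+4k+1}$, we obtain $|U|/m \geq \lambda^{1/6 - O(1/k)}$. Therefore $\gamma(\Phi) \leq n(\frac12 - \frac16) = 2d/3$, which completes the proof.

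\end{document}
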